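\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}
\title{An $\R^2$-free group that is not $\Z^k$-free}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a word hyperbolic group that acts freely on an $\R^2$-tree but does not act freely on a $\Z^k$-tree for any $k$. This disproves the conjecture of Kharlampovich, Myasnikov and Serbin that every finitely presented group acting freely on a $\Lambda$-tree acts freely on a $\Z^k$-tree. In fact the group may be chosen so that, in every free action on every $\Lambda$-tree, the ratio of two particular translation lengths is infinitely close to a fixed cubic irrational. Varying this number, we show that no subgroup of $\R$ of finite rank can take the place of $\Z$ in the conjecture. The actions are built from reduced paths, and the obstruction comes from intersecting copies of the Rauzy gasket.

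MSC Classification: 20E08; 20F65, 20F67, 37E05
\end{abstract}

\keywords{$\Lambda$-tree, free action, covering tree, hyperbolic group, Rauzy gasket}
\maketitle

\section{Introduction and Main Results}

In this paper we construct finitely presented groups that act freely on trees, but can do so only with irrational ratios of lengths. Let $\Lambda$ be an ordered abelian group. A \textit{$\Lambda$-tree} is the analog of an $\R$-tree in which distances belong to $\Lambda$. All of our actions are isometric, and an action is called \textit{free} if for $g\neq 1$ neither $g$ nor $g^2$ has a fixed point. A group having such an action on a $\Lambda$-tree is called \textit{$\Lambda$-free}. Each of its elements $g\neq1$ then has a positive translation length $\ell(g)\in\Lambda$. Products such as $\Z^k$, $\R^k$ and $\Z\times\R$ are ordered lexicographically, with the first coordinate dominant.

Kharlampovich, Myasnikov and Serbin proved that every finitely presented $\Lambda$-free group is $\R^n$-free for some $n$ (\cite{KMS1}, \cite{KMS2}). They conjectured that the real numbers are not needed here: \textit{every finitely presented $\Lambda$-free group is $\Z^k$-free for some $k$}. This is Conjecture 1 of \cite{KMS1}, which they call their main conjecture about $\Lambda$-free groups. It is false.

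\begin{theorem}\label{m1}
There is a word hyperbolic (hence finitely presented) group that is $(\Z\times\R)$-free, and therefore $\R^2$-free, but is neither $\Z^k$-free nor $\Q^k$-free for any $k$.
\end{theorem}

The problem of describing $\Lambda$-free groups was raised by Alperin and Bass (\cite{AB}). By Rips' Theorem, a finitely generated $\R$-free group is a free product of free abelian groups and surface groups, the non-orientable surfaces of genus at most three being excluded (\cite{GLP}). Bass described free actions on $(\Z\times\Lambda)$-trees in 1991 (\cite{Ba}), and Guirardel obtained the structure of finitely generated $\R^n$-free groups in 2004 (\cite{G}). Limit groups are known to be $\Z^k$-free for suitable $k$ (\cite{KM}, see also \cite{KMS2}). Since the groups in Rips' Theorem are limit groups, the conjecture holds for $\Lambda=\R$, and the exponent $2$ in Theorem \ref{m1} is the least possible.

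One might hope to repair the conjecture by adjoining a few irrational numbers to $\Z$. The next theorem rules this out. For an integer $m\geq1$ let $\alpha_m$ be the positive root of
\begin{equation}\label{poly}
x^3-mx^2-mx-1 .
\end{equation}
Neither $1$ nor $-1$ is a root, so this polynomial is irreducible over $\Q$.

\begin{theorem}\label{m2}
For every $m\geq1$ there are a word hyperbolic $(\Z\times\R)$-free group $G_m$ and elements $u,v\in G_m$ with the following property. For every free action of $G_m$ on a $\Lambda$-tree, with $\Lambda$ arbitrary, and for all positive integers $r,s$,
\[
s\,\ell(u)<r\,\ell(v)\quad\text{if and only if}\quad \alpha_m<r/s .
\]
\end{theorem}

\begin{corollary}\label{rank}
Let $A$ be a subgroup of $\R$ such that $A\otimes\Q$ is finite dimensional. Then for all but finitely many $m$, the group $G_m$ is not $A^k$-free for any $k$.
\end{corollary}

Both theorems depend on the fact that linear relations among translation lengths can be imposed by relations in a group. By a \textit{length condition} on a group $F$ we mean a condition $\sum n_i\ell(w_i)=0$ or $\sum n_i\ell(w_i)>0$, where the sum is finite, $n_i\in\Z$ and $w_i\in F$.

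\begin{theorem}\label{m3}
Let $F$ be a finitely generated free group and $\Sigma$ a finite set of length conditions satisfied by some free action of $F$ on an $\R$-tree. Then $F$ embeds in a group $G$ such that
\begin{enumerate}
\item $G$ is word hyperbolic, and is a multiple HNN extension of a finitely generated free group along cyclic subgroups.
\item $G$ is $(\Z\times\R)$-free.
\item Every free action of $G$ on a $\Lambda$-tree satisfies $\Sigma$.
\end{enumerate}
\end{theorem}

Our trees resemble the covering $\R$-tree of Berestovski\u\i\ and Plaut (\cite{BP}). They unfold a length space into the set of its reduced paths from a basepoint, and measure distance by the length of a concatenation after cancellation. The Gromov product becomes the length of a common initial path, so the result is a tree. We use this last argument (Lemma \ref{paths}) to check the tree axioms when unfolding two kinds of spaces that are not length spaces. The first is a segment with three pairs of subsegments identified. In the second, a path may wind infinitely often around one closed geodesic and then unwind from another of the same length, so that its length lies in $\Z\times\R$. Trees of both kinds are known. The first is the tree of a system of isometries (\cite{GL}), and the second is due to Bass (\cite{Ba}; see \cite{MO} and \cite{O} for applications). We include proofs of what we need about them.

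The segment with three identifications belongs to a well-studied family, for which the relevant set of parameters is the Rauzy gasket (\cite{AR}, \cite{L}, \cite{D}, \cite{AS}). The gasket has many rational points, so a single copy of it does not give the obstruction we want. Theorem \ref{m3} allows us to tie several copies together by linear maps. We will see that three suitable copies have an irrational point in common but, for reasons of parity, no rational one. Standard facts about $\Lambda$-trees, labeled (A1)--(A5), are collected in a short appendix.

\section{Trees of Reduced Paths}

The following lemma is the argument by which the covering tree of \cite{BP} is shown to be a tree, stated for arbitrary $\Lambda$.

\begin{lemma}\label{paths}
Let $X$ be a set. Suppose that for all $x,y\in X$ we are given $d(x,y)\geq0$ in $\Lambda$ and an injective map $c_{xy}$ from the interval $[0,d(x,y)]\subset\Lambda$ to $X$, starting at $x$ and ending at $y$, called the reduced path. Suppose that
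\begin{enumerate}
\item subpaths and reversals of reduced paths, isometrically reparameterized, are reduced paths, and
\item for all $x,y,z$ the paths $c_{xy}$, $c_{xz}$, $c_{yz}$ have a common point.
\end{enumerate}
Then $(X,d)$ is a $\Lambda$-tree.
\end{lemma}

\begin{proof}
Let $o$ be a point as in (2). By (1), both $c_{xy}$ and $c_{xz}$ begin with $c_{xo}$. Their remaining parts make up the injective path $c_{yz}$, and so meet only in $o$. Thus $c_{xo}$ is their longest common initial path, and
\[
d(y,z)=d(x,y)+d(x,z)-2d(x,o).
\]
It follows that $d$ is a $\Lambda$-metric, which is geodesic by (1), and that the Gromov product $(y,z)_x$ equals $d(x,o)\in\Lambda$. Two paths that both agree with a third on an initial interval agree with each other there. Therefore $(y,z)_x\geq\min\{(y,w)_x,(w,z)_x\}$ for every $w$, and (A1) applies.
\end{proof}

\begin{proposition}\label{seg}
Let $Y$ be a simplicial tree with an $\R$-tree $T_v$ assigned to each vertex $v$. For each edge $vw$, identify a non-empty compact segment of $T_v$ isometrically with one of $T_w$. The resulting space, with its length metric, is an $\R$-tree containing each $T_v$ isometrically. If $v$ lies between $u$ and $w$ in $Y$ then $T_u\cap T_w\subset T_v$.
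\end{proposition}

\begin{proof}
First let two trees $T_1,T_2$ be glued along $I$, and write $x'$ for the point of $I$ nearest to $x$. The reduced path between points of the same tree is their geodesic. For $x\in T_1$ and $y\in T_2$ it is $[x,x']\cup[x',y']\cup[y',y]$. If also $z\in T_1$ then the center of the triple $x,z,y'$ in $T_1$ lies on the three reduced paths joining $x,y,z$. So Lemma \ref{paths} applies. Adding one vertex at a time handles finite $Y$, and the general case follows because any three points lie over a finite subtree. For the last statement, note that a chain of identifications from $T_u$ to $T_w$ follows a path in $Y$, which must visit $v$.
\end{proof}

\begin{corollary}\label{prod}
If $F$ and $F'$ act freely on $\R$-trees $T$ and $T'$ then $F\ast F'$ acts freely on an $\R$-tree, with the same translation lengths on $F$ and $F'$.
\end{corollary}

\begin{proof}
Choose $x\in T$ and $x'\in T'$. Assign copies $gT$, $gT'$ to the vertices $gF$, $gF'$ of the Bass-Serre tree, and identify $gx$ with $gx'$ for every $g\in F\ast F'$. Since the given actions are free, a point of the resulting tree lies in at most one copy of $T$ and at most one copy of $T'$. An element fixing the point therefore preserves a copy that contains it, and so is trivial.
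\end{proof}

Next we glue trees at infinity. The result is a case of the construction in \cite{Ba}.

\begin{proposition}\label{ends}
Let the free group $F$ act freely on an $\R$-tree $T$. Let $U\subset F$ be a finite set of non-trivial elements that are not proper powers, none of which is conjugate to another or to the inverse of another. Suppose that $a_1,\dots,a_n\in U$ are distinct, that $b_1,\dots,b_n\in U$ are distinct, and that $\ell(a_j)=\ell(b_j)$ for all $j$. Then
\[
G=\langle F,t_1,\dots,t_n\mid t_j^{-1}a_jt_j=b_j,\ 1\leq j\leq n\rangle
\]
is $(\Z\times\R)$-free.
\end{proposition}

\begin{proof}
Let $Y$ be the Bass-Serre tree and let $X=G\times_FT$. This is the disjoint union of the trees $T_v=gT$ over the vertices $v=gF$ of $Y$. To each oriented edge $e$ starting at $v$ we assign an end $\xi_e$ of $T_v$. The edge $e$ from $F$ to $t_jF$ has stabilizer $\langle a_j\rangle$. Let $\xi_e$ be the attracting end of $a_j$ in $T$. For the reversed edge, let $\xi_{\bar e}$ be the repelling end of $a_j=t_jb_jt_j^{-1}$ in $t_jT$. Choose Busemann functions $\beta_e$, $\beta_{\bar e}$ on these two trees, tending to $-\infty$ at the respective ends, and put
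\[
\kappa_e(x,y)=\kappa_{\bar e}(y,x)=\beta_e(x)+\beta_{\bar e}(y).
\]
The element $a_j$ lowers $\beta_e$ by $\ell(a_j)$ and raises $\beta_{\bar e}$ by $\ell(b_j)$, so it preserves $\kappa_e$. Hence $\xi$ and $\kappa$ extend equivariantly to all edges.

We claim that distinct edges at a vertex have distinct ends. The edges at the vertex $F$ correspond to the cosets $f\langle a_j\rangle$ and $f\langle b_j\rangle$. Their ends are the attracting ends of $fa_jf^{-1}$ and $fb_j^{-1}f^{-1}$, respectively. These elements are distinct for distinct edges, by our assumptions and because no non-trivial element of a free group is conjugate to its inverse. Now suppose that two of them have the same attracting end. Their commutator fixes a ray, so they commute and are positive powers of one element of $F$. Not being proper powers, they are equal. This proves the claim.

For $x,y$ in the same $T_v$, the reduced path is the geodesic, with length $(0,d_{T_v}(x,y))$. Otherwise let $e_1,\dots,e_k$ be the geodesic of $Y$ from the vertex of $x$ to that of $y$. The reduced path consists of
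\[
[x,\xi_{e_1}),\quad(\xi_{\bar e_1},\xi_{e_2}),\quad\dots,\quad(\xi_{\bar e_{k-1}},\xi_{e_k}),\quad(\xi_{\bar e_k},y],
\]
where the intermediate lines exist by the claim. Put $x_0=x$, $x_k=y$, choose $x_i$ on the $i$th line, and define
\[
d(x,y)=\Big(k,\ \sum_{i=1}^k\kappa_{e_i}(x_{i-1},x_i)\Big)\in\Z\times\R .
\]
The choice of $x_i$ does not matter, since the Busemann functions of the two ends of a line have constant sum on it. It follows that $d$ is additive along reduced paths. Moreover, $d(x,\cdot)$ maps the first ray onto $\{0\}\times[0,\infty)$, the $i$th line onto $\{i\}\times\R$, and the last ray onto the rest of $[0,d(x,y)]$, in each case isometrically. This gives the first condition of Lemma \ref{paths}.

Given $x,y,z\in X$, let $v$ be the center in $Y$ of their vertices. Replace each of the three points that is not in $T_v$ by the end $\xi_e$, where $e$ is the edge at $v$ leading toward it. The ends that occur are distinct by the claim. So the resulting triple has a center in $T_v$, and this point lies on all three reduced paths. Thus $X$ is a $(\Z\times\R)$-tree on which $G$ acts isometrically. An element with a fixed point preserves the tree $T_v$ containing that point, and so is trivial. Since $G$ is torsion-free, the action is free.
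\end{proof}

Conjugating one element to another forces their lengths to be equal. The following example turns equalities into sums.

\begin{example}\label{theta}
Let $a\geq b>0$. Join two vertices by edges $e_0,e_1,e_2$ of lengths $b/2$, $a-b/2$, $b/2$. The reduced loops $x=e_0e_1^{-1}$ and $y=e_0e_2^{-1}$ form a basis of the loop group, which acts freely on the covering tree with
\[
\ell(x)=\ell(xy^{-1})=a,\qquad \ell(y)=b,\qquad\ell(xy)=a+b .
\]
On the other hand, consider any free action of $\langle x,y\rangle$ on a $\Lambda$-tree with $\ell(x)=\ell(xy^{-1})$. Then $\ell(xy^{-1})<\ell(x)+\ell(y)$, so $\ell(xy)=\ell(x)+\ell(y)$ by (A4).
\end{example}

\begin{proof}[Proof of Theorem \ref{m3}]
Let $\ell_0$ be the length function of the given action. We will repeatedly add a free factor to $F$, extend $\ell_0$ by Corollary \ref{prod}, and modify $\Sigma$. At each step $\ell_0$ will satisfy the new conditions, and these will imply the old ones in every free action on a $\Lambda$-tree.

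For an inequality $\sum n_i\ell(w_i)>0$, add a factor $\langle z\rangle$ acting on a line with $\ell_0(z)=\sum n_i\ell_0(w_i)$, and replace the inequality by $\sum n_i\ell(w_i)=\ell(z)$. Now all conditions are equations. Since $\ell(w^n)=|n|\ell(w)$, each non-vacuous one may be written as
\[
\ell(w_1)+\dots+\ell(w_r)=\ell(w_1')+\dots+\ell(w_s'),\qquad r,s\geq1,
\]
where the elements are non-trivial and not proper powers, and repetitions are allowed. Suppose that one side has at least two terms, say $r\geq 2$ and $\ell_0(w_1)\geq\ell_0(w_2)$. Add a factor $\langle x,y\rangle$ as in Example \ref{theta}, with $a=\ell_0(w_1)$ and $b=\ell_0(w_2)$. Add the conditions
\[
\ell(x)=\ell(xy^{-1}),\qquad\ell(x)=\ell(w_1),\qquad\ell(y)=\ell(w_2),
\]
and replace $\ell(w_1)+\ell(w_2)$ by $\ell(xy)$ in the equation under consideration. After finitely many steps every condition has the form $\ell(w)=\ell(w')$, with $w,w'$ non-trivial and not proper powers.

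Let $U$ be a set of representatives, up to conjugacy and inversion, of the elements that occur. Partition $U$ according to the value of $\ell_0$. List each class as $u_1,\dots,u_k$, and for each $i<k$ adjoin a stable letter conjugating $u_i$ to $u_{i+1}$. The resulting group $G$ contains $F$ and is $(\Z\times\R)$-free by Proposition \ref{ends}. In each remaining condition, $w$ is conjugate in $G$ to $w'$ or its inverse. This proves (2) and (3).

The subgroups $\langle u\rangle$, $u\in U$, form a malnormal family in the free vertex group. Hence a non-trivial element of $G$ fixes at most two edges at any vertex of the Bass-Serre tree, and a reduced edge path fixed by it runs monotonically through one of the lists $u_1,\dots,u_k$. Such paths have bounded length, so the splitting is acylindrical. Cyclic subgroups of free groups are quasiconvex, and therefore $G$ is hyperbolic by the Bestvina-Feighn Combination Theorem (\cite{BF}).
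\end{proof}

\section{Segments with Three Periods}

Throughout this section, a vector $q=(q_1,q_2,q_3)\in\Lambda^3$ determines
\[
L=q_1+q_2+q_3,\qquad p_i=L-q_i ,
\]
so that $p_1+p_2+p_3=2L$. We denote by $S_i$ the linear map that subtracts from the $i$th coordinate the sum of the other two. For example, $S_1q=(q_1-q_2-q_3,q_2,q_3)$.

\begin{definition}
In a free action on a $\Lambda$-tree, a basis $(g_1,g_2,g_3)$ of a free subgroup of rank three is a triple of type $q$ if $\ell(g_i)=p_i$ and the three axes contain a common segment $D$ of length $L$, along which all $g_i$ translate in the same direction.
\end{definition}

Identifying $D$ with $[0,L]$, we then have $g_i(s)=s+p_i$ whenever $0\leq s\leq q_i$. The next lemma is the Arnoux-Rauzy algorithm (\cite{AR}) carried out in a $\Lambda$-tree. For finite words with three periods, compare \cite{CMR}.

\begin{lemma}\label{rauzy}
If a free action has a triple of type $q$ then all $q_i$ are positive, and for some $i$ the action has a triple of type $S_iq$.
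\end{lemma}

\begin{proof}
If $q_3\leq0$ then $p_1+p_2=L+q_3\leq L$. Both $g_1g_2$ and $g_2g_1$ then take $0\in D$ to $p_1+p_2$, so they are equal, a contradiction. By symmetry all $q_i$ are positive. If $p_i=p_j$ then $g_i(0)=g_j(0)$, so $i=j$. We may therefore assume that $p_1<p_2,p_3$.

For $j=2,3$, the element $g_1^{-1}g_j$ takes $s$ to $s+p_j-p_1$ for all $s\in[0,q_j]$. By (A3) it has translation length $p_j-p_1=q_1-q_j$, and its axis contains $[0,q_1]$. The coordinates of $S_1q$ have sum $q_1$, and we conclude that $(g_1,g_1^{-1}g_2,g_1^{-1}g_3)$ is a triple of type $S_1q$.
\end{proof}

Triples can be recognized by length conditions.

\begin{lemma}\label{recog}
In a free action on a $\Lambda$-tree, let $(g_1,g_2,g_3)$ be a basis of a free subgroup. Let $q\in\Lambda^3$, let $N$ be a positive integer, and suppose that for all $i\neq j$,
\begin{equation}\label{cond}
\ell(g_i)=p_i,\qquad Np_i>L,\qquad \ell(g_i^Ng_j^{-N})=N(p_i+p_j)-2L .
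\end{equation}
Then $(g_1,g_2,g_3)$ is a triple of type $q$.
\end{lemma}

\begin{proof}
We have $2L=\sum\ell(g_i)>0$, so
\[
N|p_i-p_j|<\ell(g_i^Ng_j^{-N})<N(p_i+p_j).
\]
By (A4), the axes of $g_i$ and $g_j$ meet in a segment $D_{ij}$ of length exactly $L$, along which the two elements translate in the same direction. By (A2) the three axes have a common point $o$. Suppose that $D_{ij}$ extends from $o$ a distance $d_{ij}$ forward, and hence $L-d_{ij}$ backward. The tree inequality for the three forward half-axes at $o$ says that the minimum of $d_{12},d_{13},d_{23}$ is attained at least twice. For the backward half-axes it says the same of the maximum. So the three numbers are equal, and the three segments coincide.
\end{proof}

\begin{notation}\label{mat}
Fix $m\geq1$ and put
\[
\alpha=\alpha_m,\qquad \omega=(\alpha^2,\alpha,1),\qquad M(x,y,z)=(mx+my+z,\ x,\ y).
\]
Then $M\omega=\alpha\omega$ and $\alpha>1$. We call a real vector positive if all its coordinates are positive. For positive $w=(x,y,z)$ we have
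\begin{equation}\label{undo}
S_1^jMw=((m-j)(x+y)+z,\ x,\ y),\qquad0\leq j\leq m.
\end{equation}
These vectors are positive. For $j<m$ the first coordinate exceeds the sum of the others, and for $j=m$ we obtain a permutation of $w$.
\end{notation}

We now unfold the segment $[0,L]$ with the identifications $s\sim s+p_i$. The quotient is not a length space, and freeness of the action, which is automatic in \cite{BP}, requires a proof.

\begin{proposition}\label{exist}
Let $q$ be a positive real multiple of $\omega$. The free group $F$ on $g_1,g_2,g_3$ has a free action on an $\R$-tree that satisfies (\ref{cond}) for every integer $N>L/\min p_i$.
\end{proposition}

\begin{proof}
Let $D=[0,L]$ and let $T$ be the quotient of $F\times D$ by the identifications
\[
(gg_i,s)\sim(g,s+p_i),\qquad 0\leq s\leq q_i .
\]
Proposition \ref{seg}, applied to the Cayley tree, shows that $T$ is an $\R$-tree. The group $F$ acts on it by left multiplication. Let $\chi:F\to\R$ be the homomorphism with $\chi(g_i)=p_i$. The function $(g,s)\mapsto\chi(g)+s$ is well defined on $T$.

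For $1\neq w\in\ker\chi$, choose a cyclically reduced word conjugate to $w$. The values of $\chi$ on its prefixes are the vertices of a closed walk in $\R$. Let $\rho$ be the diameter of this walk, which does not depend on the word chosen. We claim that
\begin{equation}\label{range}
\rho>L .
\end{equation}
The smallest of the $p_i$ is $p_1$. Pass to the basis $h_1=g_1$, $h_j=g_jg_1^{-1}$ $(j=2,3)$. The values of $\chi$ on this basis are the numbers $p_i'$ belonging to $q'=S_1q$, and $L'=L-p_1$. Substituting $g_j=h_jh_1$ inserts a new vertex in each step $g_j^{\pm1}$ of the walk, at distance $p_1$ below its upper end. At each local maximum of the cyclic walk there is now a pair $h_1h_1^{-1}$, which we cancel. Every old vertex that remains was the lower end of a step of size at least $p_1$. Thus the maximum of the walk has dropped by at least $p_1$, and its minimum has not dropped. Further cancellation only removes vertices. So the diameter $\rho'$ computed in the new basis satisfies $\rho'\leq\rho-p_1$, that is,
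\[
\rho-L\geq\rho'-L' .
\]
By (\ref{undo}) this step can be performed $m$ times, after which $q$ has been replaced by a permutation of $q/\alpha$. We relabel the basis and continue indefinitely. The diameters stay non-negative while the values of $L$ tend to $0$, and hence $\rho\geq L$. Finally, $\rho$ is an integer combination of $p_1,p_2,p_3$. These numbers are linearly independent over $\Q$, so $L=\frac12(p_1+p_2+p_3)$ is not such a combination. This proves (\ref{range}).

Suppose that some $w\neq1$ has a fixed point. After conjugating we may assume that the point is $(1,s)=(w,s)$, and then $\chi(w)=0$. By Proposition \ref{seg} the point lies in $uD$ for every prefix $u$ of the reduced word $w$, so $\chi(u)\in[s-L,s]$. The cyclic reduction of $w$ is a subword of $w$, and therefore $\rho\leq L$, contrary to (\ref{range}). Thus the action is free.

By (A3), $\ell(g_i)=p_i$ and the axis of $g_i$ is $\bigcup_n g_i^nD$. For $i\neq j$ the vertex $1$ of the Cayley tree lies between any power of $g_i$ and any power of $g_j$. So by Proposition \ref{seg} the two axes meet exactly in $D$, and (A4) gives the last equation of (\ref{cond}).
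\end{proof}

\begin{definition}
Let $C=[0,\infty)^3$. We denote by $\cR$ the set of all $w\in C$ for which there is an infinite sequence $i_1,i_2,\dots$ such that $S_{i_n}\cdots S_{i_1}w\in C$ for all $n$.
\end{definition}

This is the cone over the Rauzy gasket. It is invariant under positive scalars and permutations of the coordinates. By K\"onig's Lemma it suffices to have such sequences of every finite length, so $\cR$ is closed. The next proposition reduces Theorems \ref{m1} and \ref{m2} to statements about $\cR$. The standard part map $\theta_c$ is defined in (A5).

\begin{proposition}\label{group}
Let $\Phi\subset\Z[x]$ be a finite set with $f(\alpha)>0$ for all $f\in\Phi$. There are a word hyperbolic $(\Z\times\R)$-free group $G$ and non-trivial elements $z_1,z_2,z_3\in G$ with the following property. Given a free action of $G$ on a $\Lambda$-tree, put $c=\ell(z_1)+\ell(z_2)+\ell(z_3)$ and define $w\in\R^3$ by $w_i=\theta_c(\ell(z_i))$. Then $w\in C\setminus\{0\}$ and
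\[
f(M)w\in\cR\quad\text{for all }f\in\Phi .
\]
\end{proposition}

\begin{proof}
For each $f\in\Phi$ take a free group on $g_1^f,g_2^f,g_3^f$, acting as in Proposition \ref{exist} with the vector $f(M)\omega=f(\alpha)\omega$. Take also cyclic groups $\langle z_i\rangle$ acting on lines with $\ell(z_i)=\omega_i$. By Corollary \ref{prod} the free product $F$ of all these groups acts freely on an $\R$-tree. Fix an integer $N>(\alpha^2+\alpha+1)/(\alpha+1)$.

Let $\Sigma$ consist, for each $f$, of the conditions (\ref{cond}) on $g_1^f,g_2^f,g_3^f$, with $q$ replaced by
\[
q^f=f(M)\big(\ell(z_1),\ell(z_2),\ell(z_3)\big).
\]
Since $f(M)$ is an integer matrix these are length conditions, and our action satisfies them. Let $G$ be given by Theorem \ref{m3}.

In a free action of $G$ on a $\Lambda$-tree, $(g_1^f,g_2^f,g_3^f)$ is a triple of type $q^f$ by Lemma \ref{recog}. Applying Lemma \ref{rauzy} repeatedly, we find $i_1,i_2,\dots$ such that $q^f$ and all the vectors $S_{i_n}\cdots S_{i_1}q^f$ have positive coordinates in $\Lambda$. These coordinates are integer combinations of the $\ell(z_i)$. We may therefore apply the order preserving homomorphism $\theta_c$ to them, and obtain $f(M)w\in\cR$. The coordinates of $w$ are non-negative and have sum $1$.
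\end{proof}

\section{Intersections of Gaskets}

\begin{lemma}\label{odd}
No vector with three odd integer coordinates belongs to $\cR$.
\end{lemma}

\begin{proof}
Each $S_i$ takes such a vector to another one. As long as the vectors remain in $C$ their coordinates are at least $1$, so each step lowers the sum of the coordinates by at least $2$. This cannot continue forever.
\end{proof}

\begin{proof}[Proof of Theorem \ref{m1}]
Let $G$ be the group of Proposition \ref{group} for $m=1$ and
\[
\Phi=\{1,\ x-1,\ (x-1)^2\}.
\]
It is $(\Z\times\R)$-free, hence $\R^2$-free by (A1). Suppose that $G$ acts freely on a $\Z^k$-tree or a $\Q^k$-tree. By (A5) the vector $w$ is rational, and after positive scaling we may assume that its coordinates are integers, not all even. Put $B=M-I$, so that
\[
B(x,y,z)=(y+z,\ x-y,\ y-z).
\]
Then $w$, $Bw$ and $B^2w$ all belong to $\cR$. Modulo $2$, the map $B$ acts on a basis by
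\[
(1,0,0)\mapsto(0,1,0)\mapsto(1,1,1)\mapsto(0,0,0).
\]
Thus $B^3\equiv0$, and $(1,1,1)$ is the only non-zero vector in the kernel of $B$ modulo $2$. The last of $w,Bw,B^2w$ that is non-zero modulo $2$ therefore has three odd coordinates. This contradicts Lemma \ref{odd}.
\end{proof}

With more copies of the gasket we can cut the intersection down to a single ray. We return to arbitrary $m$.

\begin{proposition}\label{isol}
There is a finite set $\Phi\subset\Z[x]$, with $f(\alpha)>0$ for all $f\in\Phi$, such that every $w\in C$ satisfying $f(M)w\in\cR$ for all $f\in\Phi$ is a multiple of $\omega$.
\end{proposition}

\begin{proof}
The matrix $M^3$ has positive entries. By the Perron-Frobenius Theorem,
\begin{equation}\label{pf}
\bigcap_{n\geq0}M^nC=[0,\infty)\,\omega ,
\end{equation}
and $\alpha^{-n}M^nw$ converges to a positive multiple of $\omega$ for each $w\in C\setminus\{0\}$. Let $C^\circ$ be the set of positive vectors and consider the open cone $\Omega=C^\circ\setminus\cR$. For $w\in C^\circ$ there is at most one $i$ with $S_iw\in C$. If moreover $w\in\cR$, then there is such an $i$, and $S_iw\in\cR$. So (\ref{undo}) shows that for positive $w$, $Mw\in\cR$ implies $w\in\cR$. In other words,
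\begin{equation}\label{inv}
M\Omega\subset\Omega .
\end{equation}

We claim that $\Omega$ meets every $M$-invariant subspace $E\subset\R^3$ of dimension at least two that contains $\omega$. Otherwise $J=E\cap C^\circ$ lies in $\cR$. The sets $\{w\in J:S_iw\in C\}$ are then disjoint, closed in $J$, and cover $J$. Since $J$ is convex and contains $\omega$, it equals the first of these sets, and $S_1J\subset\cR$. The set $S_1J$ is open in $S_1E$, lies in $C$, and contains the positive vector $S_1\omega$. A coordinate vanishing at one of its points would vanish on all of $S_1E$, so $S_1J\subset C^\circ$. We may therefore repeat the argument, and after $m$ steps we have $S_1^mJ\subset C^\circ$. Since $M^{-1}$ is $S_1^m$ followed by a permutation of coordinates, this gives $M^{-1}J\subset J$. Then $J\subset M^nC$ for all $n$, contradicting (\ref{pf}). The claim is proved.

For $f\in\Z[x]$ with $f(\alpha)>0$ let $\Omega_f=\{w:f(M)w\in\Omega\}$. This is an open cone, and $M\Omega_f\subset\Omega_f$ by (\ref{inv}). Suppose that $w\in C$ is not a multiple of $\omega$. The invariant subspace $E=\R[M]w$ contains $w$ and, by the convergence noted above, also $\omega$. So $E$ meets $\Omega$. Since $\Q[M]w$ is dense in $E$, after clearing denominators we find $f\in\Z[x]$ with $f(M)w\in\Omega$. Pairing this positive vector with a positive left eigenvector of $M$ shows that $f(\alpha)>0$. Thus $w\in\Omega_f$.

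The set
\[
K=\{w\in C:w_1+w_2+w_3=1\}\setminus MC^\circ
\]
is compact and contains no multiple of $\omega$. It is therefore covered by the $\Omega_f$ with $f$ in some finite set $\Phi$. Now let $w\in C$ be any vector that is not a multiple of $\omega$. By (\ref{pf}) there is a largest $n\geq0$ with $w\in M^nC$. A positive multiple of $M^{-n}w$ lies in $K$, hence in $\Omega_f$ for some $f\in\Phi$. Then $w\in\Omega_f$, and so $f(M)w\notin\cR$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{m2}]
Let $G_m$ be the group of Proposition \ref{group} for the set $\Phi$ of Proposition \ref{isol}, and put $u=z_2$, $v=z_3$. In any free action the vector $w$ is a positive multiple of $\omega$, so
\[
\theta_c\big(r\ell(v)-s\ell(u)\big)=(r-s\alpha_m)\,w_3,\qquad w_3>0 .
\]
This number is non-zero because $\alpha_m$ is irrational. Since $\theta_c$ preserves order, $r\ell(v)-s\ell(u)$ has the same sign as $r-s\alpha_m$.
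\end{proof}

\begin{proof}[Proof of Corollary \ref{rank}]
The subfield of $\R$ generated by $A$ is finitely generated, so its algebraic elements form a number field $K$. If $G_m$ is $A^k$-free then Theorem \ref{m2} gives $\theta_{\ell(v)}(\ell(u))=\alpha_m$. By (A5), $\alpha_m$ is a ratio of elements of $A$ and so belongs to $K$. From (\ref{poly}), the algebraic integers $\alpha_m$ and $1+\alpha_m$ have norms $1$ and $2$ in $\Q(\alpha_m)$. Hence $(-\alpha_m,1+\alpha_m)$ is a solution of $x+y=1$ in units of the ring $\mathcal{O}_K[1/2]$. By the Siegel-Mahler Theorem this equation has only finitely many such solutions (see \cite{EG}). Since the numbers $\alpha_m$ are distinct, only finitely many $m$ can occur.
\end{proof}

We do not know exactly which real numbers can take the place of $\alpha_m$ in Theorem \ref{m2}. In particular, can a finitely presented $\Lambda$-free group force a transcendental ratio?

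\section{Appendix}

Here we state the facts about $\Lambda$-trees used above. For the general theory see \cite{AB} or Chapters 2 and 3 of \cite{Ch}. In (A2)--(A4) the action is assumed to be free.

\smallskip
(A1) In a $\Lambda$-metric space put $(y,z)_x=\frac12(d(x,y)+d(x,z)-d(y,z))$. A geodesic $\Lambda$-metric space is a $\Lambda$-tree if and only if all these Gromov products lie in $\Lambda$ and satisfy the tree inequality $(y,z)_x\geq\min\{(y,w)_x,(w,z)_x\}$. If $\Lambda$ is an ordered subgroup of $\Lambda'$ then every $\Lambda$-free group is $\Lambda'$-free.

\smallskip
(A2) For $g\neq1$ the displacement $d(x,gx)$ has a minimum $\ell(g)>0$, and we put $\ell(1)=0$. The points where the minimum is attained form a linear subtree, the \textit{axis} of $g$, along which $g$ translates by $\ell(g)$. Conjugate elements have the same length. For $n\neq0$, the element $g^n$ has the same axis as $g$ and length $|n|\ell(g)$. Three axes that meet pairwise have a common point.

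\smallskip
(A3) Suppose that a segment is identified with $[0,t+\varepsilon]$, where $t,\varepsilon>0$, and that $g(s)=s+t$ for $0\leq s\leq\varepsilon$. Then $\ell(g)=t$ and the segment lies in the axis of $g$. Indeed, the segments from $g(0)$ to $0$ and to $g^2(0)$ leave in different directions, so $0$ is on the axis and $\ell(g)=t$. The points $\varepsilon$ and $g(\varepsilon)$ are also displaced by $t$, and the axis is convex.

\smallskip
(A4) Let $x,y\neq1$. If their axes share no non-degenerate segment along which $x$ and $y$ translate in the same direction, then $\ell(xy^{-1})\geq\ell(x)+\ell(y)$. If they do share such a segment, then $\ell(xy)=\ell(x)+\ell(y)$ and one of the following holds.
\begin{enumerate}
\item The axes meet in a segment of length $\delta<\min\{\ell(x),\ell(y)\}$, and $\ell(xy^{-1})=\ell(x)+\ell(y)-2\delta$.
\item The axes share a segment of length $\min\{\ell(x),\ell(y)\}$, and $\ell(xy^{-1})\leq|\ell(x)-\ell(y)|$.
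\end{enumerate}

\smallskip
(A5) Let $0<c\in\Lambda$. On the subgroup of all $a$ such that $|a|\leq nc$ for some integer $n$, the \textit{standard part}
\[
\theta_c(a)=\inf\{r/s:\ r,s\in\Z,\ s>0,\ sa\leq rc\}
\]
is a homomorphism to $\R$. It satisfies $\theta_c(c)=1$, and $\theta_c(a)\geq0$ whenever $a\geq0$. If $\Lambda=A^k$ for a subgroup $A\subset\R$, and $c_i$ is the first non-zero coordinate of $c$, then $\theta_c(a)=a_i/c_i$.

\end{document}
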